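\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\title[Typical solutions of the non-Hamiltonian fifth order KdV]{Global Existence and Almost Periodicity for Typical Small Solutions of the Non-Hamiltonian Periodic Fifth Order KdV}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
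We study the long time behavior of the periodic fifth order KdV with general coefficients. In general this equation is not Hamiltonian, does not conserve the $L^2$ norm, and is only known to be well-posed locally in time. For all coefficients outside a countable union of surfaces, we show that a small Gaussian datum of large but finite Sobolev regularity generates, with probability close to one, a global solution. This solution is almost periodic and lies on an invariant torus of full dimension, with polynomially decaying amplitudes. No external parameters are used. The proof combines differentiation-by-parts, a spectral estimate for the twist matrix, and a KAM iteration in which resonant terms are kept and shown to be small on average.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We consider real solutions of the fifth order KdV
\begin{equation}\label{eq}
u_t-\partial_x^5u+\alpha\partial_x(u^3)+\beta\partial_x(\partial_xu)^2+\gamma\partial_x(u\partial_x^2u)=0,\qquad u(0)=u_0,
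\end{equation}
on $\mathbb T=\mathbb R/2\pi\mathbb Z$, with $\alpha,\beta,\gamma\in\mathbb R$. The local theory covers all coefficients. Tsugawa \cite{Ts} treated smooth data, McConnell \cite{Mc} reached $H^s$ for $s>35/64$, and Kato and Tsugawa \cite{KT} proved existence and unconditional uniqueness in $C_tH^s$ for $s\ge1$.

The global theory is much narrower. If $\gamma=2\beta$, the equation is Hamiltonian and its conservation laws make smooth solutions global. If also $\alpha=-2\beta^2/5$, it belongs to the KdV hierarchy and its solutions are almost periodic \cite{KP,KM}. In general, however,
\[
\frac d{dt}\int u^2\,dx=(2\beta-\gamma)\int(\partial_xu)^3\,dx,
\]
and no coercive conserved quantity is known. This is the case for the model equation of \cite{Mc},
\begin{equation}\label{toy}
u_t-\partial_x^5u+2\partial_x(u\partial_x^2u)=0.
\end{equation}
Apart from special solutions and special coefficients, we know of no global existence theorem for $\gamma\ne2\beta$, however small and smooth the data.

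We show that typical small solutions are nevertheless global, and that they behave for all time like those of the integrable equation. Let $(g_n)_{n\ge1}$ be independent standard complex Gaussians, $g_{-n}=\overline{g_n}$, and
\begin{equation}\label{data}
u_0(x)=\varepsilon\sum_{n\ne0}|n|^{-s}g_ne^{inx}.
\end{equation}
Almost surely, $u_0\in H^r$ exactly when $r<s-1/2$. The coefficients enter through
\begin{equation}\label{kl}
\kappa=3\alpha+\frac{\beta\gamma}5-\frac{(2\beta-\gamma)^2}{15},\qquad\lambda=\frac25(2\beta-\gamma)^2.
\end{equation}

\begin{theorem}\label{main}
There are absolute constants $s_0,c>0$ and a countable set $\Sigma\subset(0,\frac3{10})\setminus\{\frac16\}$ with the following property. Assume that
\begin{equation}\label{nd}
\kappa+\mu\lambda\ne0\qquad\text{for all }\mu\in\Sigma\cup\{0\}.
\end{equation}
Let $s\ge s_0$, and let $\varepsilon>0$ be small in terms of $\alpha,\beta,\gamma,s$. Then, with probability at least $1-\varepsilon^c$, the solution of \eqref{eq} with datum \eqref{data} exists for all $t\in\mathbb R$ and satisfies the following.
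\begin{itemize}
\item[I)] $u(t)=U(\omega t)$, where $\omega\in\mathbb R^{\mathbb N}$ and $U:\mathbb T^{\mathbb N}\to H^r(\mathbb T)$ is continuous and injective for $r<s-1/2$. For every $\varphi\in\mathbb T^{\mathbb N}$, $U(\varphi+\omega t)$ is a solution.
\item[II)] $\ell\cdot\omega\ne0$ for every finitely supported integer sequence $\ell\ne0$ with $\sum n\ell_n=0$.
\item[III)] $\sup_t\big||\widehat u(t,n)|-|\widehat{u_0}(n)|\big|\le\varepsilon^{1+c}|n|^{-s}\log(1+|n|)$ for all $n\ne0$.
\end{itemize}
In particular, $u$ is bounded and almost periodic in $H^r$, and is not quasi-periodic.
\end{theorem}

For each $(\beta,\gamma)$, condition \eqref{nd} excludes at most countably many $\alpha$. It holds if $\kappa>0$ or $\kappa<-\frac3{10}\lambda$, and hence near every Hamiltonian triple with $15\alpha+2\beta^2\ne0$. For \eqref{toy} we have $-\kappa/\lambda=1/6$, which gives the following.

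\begin{corollary}
The conclusions of Theorem \ref{main} hold for \eqref{toy}.
\end{corollary}

\begin{remark}
The theorem concerns mean-zero data, our $s_0$ is very large, and we do not know whether $\Sigma$ can be taken empty. We make no claim about the data in the exceptional event.
\end{remark}

Theorem \ref{main} also belongs to KAM theory for PDE. Bourgain \cite{Bo} constructed full-dimensional tori with amplitudes $e^{-\sqrt{|n|}}$ for NLS with a random Fourier multiplier, and Cong \cite{Co} reached the decay $e^{-\log^\sigma|n|}$, $\sigma>2$. Still with external parameters, Biasco, Corsi, Gentile and Procesi \cite{BCGP} obtained sets of almost periodic Gevrey data of large measure, and Geng and Hong \cite{GH} treated a fifth order equation of KdV type. Without external parameters, Bernier, Gr\'ebert and Robert \cite{BGR} constructed infinite-dimensional tori for NLS, and Bernier and Procesi \cite{BP} full-dimensional ones. Wu and Yuan \cite{WY} constructed infinite-dimensional tori for perturbations of mKdV.

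Two problems are prominent in this literature. One is Kuksin's question \cite[Problem 7.1]{Ku} on tori with polynomially decaying actions, which Tong and Li \cite{TL} recently took up for NLS. The other, stressed in \cite{BGR}, is whether almost periodic solutions of a fixed equation are typical. Theorem \ref{main} answers both for small solutions of \eqref{eq}. Unlike the works above, it has no Hamiltonian structure to rely on.

The proof has three parts. First, we differentiate by parts twice, as in \cite{Mc,KT}. The resonant cancellations found there in low degree are needed here in every degree, and we derive them from Adler's trace \cite{Ad}.

Second, as in \cite{KuP}, we use the amplitudes to move the frequencies. When $\gamma\ne2\beta$, the matrix relating the two is far from diagonally dominant, and for $\kappa<0$ it is indefinite. We bound it from below by a virial argument.

Third, we run an iteration that opens more and more modes and removes terms up to third order in the remaining ones. These ideas come from \cite{Po,BGR}. We do not impose a Diophantine condition, since that would cost a fixed amount of regularity at each step. Instead we leave the resonant terms in place and use Markov's inequality to show that they carry a small part of an $\ell^{1/3}$ quasi-norm. An exponent below $1/2$ is what Chirikov's overlap criterion \cite{Ch} suggests.

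Sections \ref{s:not} and \ref{s:sym} fix notation and collect facts about the symbols. Section \ref{s:red} reduces the equation. Section \ref{s:est} contains the estimates used in the iteration, Section \ref{s:it} carries out one step, and Section \ref{s:pf} proves Theorem \ref{main}. The twist matrix is treated in the appendix.

\section{Notation \& Background}\label{s:not}
Constants $C$ may depend on $\alpha,\beta,\gamma$, and constants $C_s$ also on $s$. We identify a mean-zero function with its Fourier coefficients $w=(w_n)_{n\ne0}\in\ell^1$. We allow complex sequences, and call $w$ \emph{real} if $w_{-n}=\overline{w_n}$. The \emph{actions} are $I_n=w_nw_{-n}$, $n\ge1$. The space $\ell^1_5$ carries the weight $|n|^5$, and $\pi_N$ is truncation to $|n|\le N$.

An extra variable $y$ will record translations. Our vector fields are derivations $X=\sum_{n\in\mathbb Z}X_n(w)\partial_n$, with $\partial_n=\partial/\partial w_n$ and $\partial_0=\partial/\partial y$. They are sums of monomials
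\[
w_{n_1}\cdots w_{n_m}\partial_n,\qquad n=n_1+\dots+n_m.
\]
The \emph{symbol} is the coefficient in the sum over ordered tuples. We call the $n_i$ the \emph{inputs} and $n$ the \emph{output}. The \emph{legs} are the inputs together with $-n$, if $n\ne0$. Two opposite legs form a \emph{pair}. The \emph{index} of the monomial is the sequence
\[
\ell_k=\#\{\text{legs equal to }k\}-\#\{\text{legs equal to }-k\},\qquad k\ge1.
\]
It satisfies $\sum k\ell_k=0$, and indices add under commutators. We put $|\ell|=\sum|\ell_k|$ and $w^\ell=\prod w_k^{\ell_k^+}w_{-k}^{\ell_k^-}$.

Let $\nu$ be the largest $k$ with $\ell_k\ne0$, and let $N_2$ be the second largest modulus of an input. Each is set to $1$ if it does not exist. The \emph{weight} of the monomial is
\begin{equation}\label{W}
W=\nu^2\min(1,N_2/|n|),
\end{equation}
where such minima equal $1$ when $n=0$.

A field is \emph{real} if it is tangent to the real points. A real field is \emph{reversible} if the symbols of $X_n$, $n\ne0$, are imaginary and those of $X_0$ are real. The index zero part of a reversible field has the form
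\begin{equation}\label{avg}
\sum_{n\ge1}i\varpi_n(I)(w_n\partial_n-w_{-n}\partial_{-n})+\varpi_0(I)\partial_0,
\end{equation}
with $\varpi_n$ real for real $I$. We call the $\varpi_n$ its \emph{frequencies}.

Let $\PP$ be the law of \eqref{data}. Put $\varepsilon_n=\varepsilon|n|^{-s}$, $d_n=\log(1/\varepsilon_n)$, $b_n=d_n\varepsilon_n$, and
\[
\cB_A=\{w\text{ real}:|w_n|\le Ab_n\text{ for all }n\}.
\]
This set is compact in $\ell^1_5$ and in $H^r$ for $r<s-1/2$, and $\PP(\cB_1)\ge1-\varepsilon$. If continuous maps $\Phi_j$ converge uniformly to $\Phi$ on a compact set $E$, outer regularity gives
\begin{equation}\label{usc}
\limsup_j\PP(\Phi_jE)\le\PP(\Phi E).
\end{equation}

\begin{lemma}[Products]\label{prod}
Let $r_n=e^{-f(d_n)}$, where $f(0)=0$ and $0\le f'\le0.99$. Put $\vartheta_n=2^{s+2}b_n/r_n$. Then $\sum\vartheta_n\le\varepsilon^{1/200}$. If $w\in\cB_4$, $n=n_1+\dots+n_m\ne0$ and $|n_1|=\max|n_i|$, then
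\[
\prod_{i=1}^m\frac{|w_{n_i}|}{r_{n_i}}\le\frac{4b_n}{r_n}\prod_{i=2}^m\vartheta_{n_i}.
\]
\end{lemma}
\begin{proof}
We have $b_n/r_n\le d_ne^{-d_n/100}$, which gives the first claim. The ratio $b_n/r_n$ decreases in $|n|$, while $|n|^sb_n/r_n$ increases. Since $|n|\le2^{m-1}|n_1|$, we get $b_{n_1}/r_{n_1}\le2^{s(m-1)}b_n/r_n$.
\end{proof}

We use two standard facts. First \cite[Section 1.3]{Nu}, if $g$ is a standard Gaussian vector in $\mathbb R^d$ and $V$ is a polynomial vector field, then $\delta V=\langle g,V\rangle-\operatorname{div}V$ satisfies
\begin{equation}\label{gauss}
\mathbb E(\delta V)^2\le\mathbb E\big(|V|^2+\|DV\|_{HS}^2\big).
\end{equation}
Second \cite{Ad}, the trace $\operatorname{Tr}\sum a_j(x)\partial_x^j=\int a_{-1}$ on formal pseudodifferential operators is invariant under conjugation. An operator $\mathsf A=\partial_x^5+a_3\partial_x^3+a_2\partial_x^2+\cdots$ has a unique fifth root $\partial_x+\cdots$. The coefficient of $\partial_x^{-1}$ in $\mathsf A^{j/5}$ is a differential polynomial in the $a_i$ of homogeneity $j+1$, where $a_i$ counts $5-i$ and each derivative counts $1$.

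\section{Symbol Analysis}\label{s:sym}
Let $Q(a,b)=a^2+ab+b^2$ and $\Phi_m=n^5-n_1^5-\dots-n_m^5$, where $n=\sum n_i$. Then
\begin{equation}\label{fact}
\begin{aligned}
\Phi_2&=5nn_1n_2Q(n_1,n_2),\\
\Phi_3&=\tfrac52(n_1+n_2)(n_1+n_3)(n_2+n_3)(n^2+n_1^2+n_2^2+n_3^2).
\end{aligned}
\end{equation}
In particular, $\sum k^5\ell_k\ne0$ for every index $\ell\ne0$ with $|\ell|\le4$.

\begin{lemma}\label{phase}
Let $P=\max(|n|,|n_i|)$ and suppose $\Pi=|(n_1+n_2)(n_1+n_3)(n_2+n_3)|\ne0$.
\begin{itemize}
\item[I)] $|\Phi_3|\gtrsim P^2\Pi$ and $\Pi\gtrsim P$. If $n_3\ne0$, then $\Pi|n_3|\gtrsim P^2$.
\item[II)] If $|n_1|\ge|n_2|\ge|n_3|\ge0$ and $|n|\le|n_1|/10$, then $|\Phi_3|\ge n_1^4/2$.
\end{itemize}
\end{lemma}
\begin{proof}
Each of $2n$ and $2n_i$ is a signed sum of the three factors of $\Pi$, so one factor is at least $2P/3$. If the other two are at most $P/10$, then $|n_3|\ge P/5$. This gives I). In II), $|n_2+n_3|\ge0.9|n_1|$ and $|n_1+n_3|=|n-n_2|\ge0.35|n_1|$.
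\end{proof}

The cubic resonances will produce the \emph{twist matrix}
\begin{equation}\label{A}
A_{nk}=\kappa n\mathbf 1_{n=k}+\lambda\frac{nk^4}{n^4+n^2k^2+k^4},\qquad|A_{nk}|\le C\min(n,k)\min(1,k/n),
\end{equation}
for $n,k\ge1$. Thus $k^{-1}\sum_nx_nA_{nk}=((\kappa+\lambda K)x)_k$, where
\[
(Kx)_k=\sum_{n\ge1}\frac{nk^3}{n^4+n^2k^2+k^4}\,x_n.
\]
The operator $K$ is unbounded on $\ell^2$. The next proposition, proved in Section \ref{s:app}, defines the set $\Sigma$.

\begin{proposition}\label{twist}
There is a countable set $\Sigma\subset(0,\frac3{10})\setminus\{\frac16\}$ such that \eqref{nd} implies
\[
\|(\kappa+\lambda K)x\|_{\ell^2}\ge c_0\|x\|_{\ell^2}
\]
for some $c_0>0$ and all finitely supported real $x$.
\end{proposition}

\section{Reductions}\label{s:red}
Put $c_*=6\alpha+\frac25\gamma^2$ and $A_{0k}=-c_*$. Let $Z$ be the field \eqref{avg} with frequencies $\sum_kA_{nk}I_k$. We write
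\begin{equation}\label{gauge}
u(t,x)=v(t,x+y(t)),\qquad\dot y=-c_*M(v),\qquad M(v)=\tfrac12\sum_{k\ne0}v_kv_{-k}.
\end{equation}
The goal of this section is the following lemma. Its point is that large legs cost nothing when they are paired.

\begin{lemma}\label{reduce}
There is a map $\cT=\mathrm{id}+B_2+B_3$, where $B_j$ has degree $j$ and a real symbol bounded by $C$ over the largest leg, with the following property. In the variables $w=\cT(v)$ and $y$, near $w=0$, the equation is given by a reversible field
\[
X^{(0)}=\partial_x^5+Z+F.
\]
The monomials of $F_n$ have degree $m\ge4$ for $n\ne0$ and $m\ge3$ for $n=0$. Their symmetrized symbols are bounded by $C^mW$.
\end{lemma}

\subsection{Differentiation-by-Parts}
Let $\delta=\beta-\gamma/2$ and $G(a,b)=\frac\gamma2Q(a,b)+\delta ab$. Then $\dot v=\partial_x^5v+X_2+X_3$, where $X_2$ has symbol $inG(n_1,n_2)$ and $X_3=-\alpha\partial_x(v^3)+c_*M\partial_xv$. Let $B_2$ have symbol
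\[
\frac{nG(n_1,n_2)}{\Phi_2}=\frac{G(n_1,n_2)}{5n_1n_2Q(n_1,n_2)}=O\Big(\frac1{|n_1n_2|}\Big),\qquad n\ne0.
\]
This removes $X_2$ and leaves the cubic term $X_3+DB_2X_2$.

The resonant part of $DB_2X_2$ is $iv_n$ times a sum over $k$ of $v_kv_{-k}$ with coefficient
\[
-\frac{4G(n+k,-k)G(n,k)}{5kQ(n,k)}=-\frac45\Big(\frac{\gamma^2Q(n,k)}{4k}-\frac{\gamma\delta k}2-\frac{\delta^2nk(n+k)}{Q(n,k)}\Big).
\]
The term $k=n$ is counted with a factor $1/2$, and $k=-n$ is absent. For $|k|\ne|n|$, the terms $\pm k$ add up to $-\frac25\gamma^2n+\frac85\delta^2nk^4/(n^4+n^2k^2+k^4)$. The field $X_3$ contributes $(c_*-6\alpha)n$ for $|k|\ne|n|$ and $(c_*-3\alpha)n$ for $|k|=|n|$. The total is \eqref{A}, with $\kappa$ and $\lambda$ as in \eqref{kl}.

Let $B_3$ be the non-resonant part of the cubic term, with its symbol divided by $i\Phi_3$. The cubic symbol is $O(P+P^2/|n_3|)$, so Lemma \ref{phase} shows that $B_3$ has symbol $O(P^{-2})$. We obtain
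\begin{equation}\label{dbp}
\dot w=\partial_x^5w+\big(Z+DB_2X_3+DB_3X_2+DB_3X_3\big)(v).
\end{equation}
Near zero in $\ell^1$, the inverse of $\cT$ is found by iterating $v=w-B_2(v)-B_3(v)$. Substituting it in \eqref{dbp} and in the equation for $y$ defines $F$. Reversibility and the bound on $F_0$ are immediate.

\subsection{The Remainder}
\begin{proof}[Proof of Lemma \ref{reduce}]
Fix $n\ne0$ and the degree $m$. Write $\prec$ for inequalities up to a factor $C^m$, and put $\Gamma=C_0m$ with $C_0$ large.

The symbol of $F_n$ is a sum over at most $C^m$ trees, averaged over the assignments of the inputs to the leaves. The root is one of the four nonlinear terms in \eqref{dbp}, and the other vertices are $B_2$ or $B_3$. The tree consisting of $Z$ alone is omitted.

A vertex other than the root is bounded by $C$ over its largest leg, and by $C/|pp'|$ for any two of its inputs $p,p'$. Let $P$ and $P_3$ be the largest and third largest legs of the root. The roots $DB_2X_3$ and $DB_3X_3$ are $O(1)$, and $Z$ is $O(P)$. The root $DB_3X_2$ is $O(P^2/P_B)$, where $P_B$ is the largest leg of its factor $B_3$. Hence every root is
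\begin{equation}\label{root}
O\big(P^2/\max(|n|,P_3)\big).
\end{equation}
Let $N$ be the largest leg of the whole monomial. Each tree is then $\prec N^2/|n|$. Since $W\ge\nu^2/|n|$, this suffices if $\nu\ge N/\Gamma$.

Assume from now on that $\nu<N/\Gamma$. Remove one pair of modulus $N$, and let $N'$ be the largest remaining leg. If $N'>\nu$, there is a second pair, of modulus $N'$.

\textbf{Case I, $N'\ge N/\Gamma$:} Four legs of modulus at least $N/\Gamma$ form two pairs, and at least three of them are inputs. Thus $W\ge1/\Gamma$. We show that each tree is $\prec1$.

Follow these inputs towards the root. Suppose that one of the paths meets a non-root vertex with another input of modulus at least $N/(4m\Gamma)$. The first such vertex is $\prec N^{-2}$, and we are done. Otherwise the paths are disjoint and their frequencies keep at least half their size. The root then has four legs $\succ N$, so it is $\prec N$ by \eqref{root}. If some path contains a non-root vertex, that vertex is $\prec N^{-1}$, and we are again done.

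It remains to consider the case where the four legs belong to the root. They sum to zero, so the root cannot have exactly five legs. Nor can it be $Z$, as that would be the omitted tree. Hence it is $DB_3X_3$, which is bounded.

\textbf{Case II, $N'<N/\Gamma$:} Replace the top pair by $\pm z$ and keep the other legs fixed. For $|z|\ge\Gamma N'$, every partial sum of legs is either independent of $z$ or equal to $\pm z+O(mN')$. So the restrictions on the summations do not depend on $z$, and the symbol is a rational function $S(z)$.

For complex $|z|\ge\Gamma N'$, every denominator that involves $z$ is comparable to its leading term. Hence $S$ has no poles there, and all the vertex bounds remain valid. On the circle $|z|=\Gamma N'$ we get $|S|\prec\nu^2$. This follows from \eqref{root} if $N'\le\nu$, and from the argument of Case I if $N'>\nu$.

Suppose first that both top legs are inputs, so that $W=\nu^2$. A tree can grow faster than $|z|$ only if both legs enter the factor $X_2$ of the root $DB_3X_2$ directly. The output of $X_2$ is then $0$, and the term vanishes. Thus $S=O(|z|)$ at infinity. Since $S$ is even, it is bounded, and the maximum principle gives $|S(N)|\prec\nu^2$.

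Suppose next that one top leg is the output, so that $W=\nu^2N'/N$. By the maximum principle for $zS(z)$, it suffices to show that $S(\infty)=0$.

To see this, linearize at a trigonometric polynomial $v$, act on $e^{izx}$ with $z$ large, and expand in $1/z$, degree by degree in $v$. The linearized field in the variable $v$ is a differential operator $\mathsf A=\partial_x^5+a_3\partial_x^3+\dots+a_0$. Here $a_j$ has homogeneity $5-j$ if $v$ counts $2$ and $M$ counts $4$. The derivative $D\cT(v)$ becomes a formal operator $\mathsf T=1+O(\partial_x^{-1})$. By the chain rule, the linearized field in the variable $w$ is
\[
\widetilde{\mathsf A}=\mathsf T\mathsf A\mathsf T^{-1}+\dot{\mathsf T}\mathsf T^{-1}=\partial_x^5+\tilde a_1\partial_x+\tilde a_0+\cdots,
\]
where the last form follows from \eqref{root}.

The term $\dot{\mathsf T}\mathsf T^{-1}$ has order $-1$, so it changes the power $j/5$ only at order $j-6$. Therefore
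\[
\tfrac35\int\tilde a_1=\operatorname{Tr}\mathsf A^{3/5}=c'\int v^2,\qquad\tfrac45\int\tilde a_0=\operatorname{Tr}\mathsf A^{4/5}=0.
\]
Indeed, the densities of homogeneity $4$ are $v^2$, $v_{xx}$ and $M$, and those of homogeneity $5$ are $vv_x$ and $v_{xxx}$. The quadratic part of $\int\tilde a_1$ comes from $Z$ alone, and $A_{zk}\to0$ as $z\to\infty$. So $c'=0$. The diagonal part of the symbol of $DF$ thus vanishes at $z=\infty$. Since $\cT$ is invertible as a power series, this holds for each multilinear symbol, and $S(\infty)=0$.
\end{proof}

\subsection{The Change of Measure}
By Lemma \ref{prod} with $f=0$, the map $\cT$ moves the $n$th coordinate by at most $C\varepsilon^{1/200}b_n$ on $\cB_4$. Hence $\cT^{-1}$ maps $\cB_2$ into $\cB_3$. The next lemma is a simple case of Ramer's argument \cite{Ra}.

\begin{lemma}\label{ramer}
For compact $E\subset\cB_1$ we have $\PP(E)\le2\PP(\cT E)+C_s\varepsilon^2$.
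\end{lemma}
\begin{proof}
In the variables $g_n=v_n/\varepsilon_n$, write $\cT=\mathrm{id}+V$. The symbol bounds and Minkowski's inequality give
\[
\|V_n\|_{L^2(\PP)}\le\frac{C_s\varepsilon}{|n|},\qquad\Big\|\frac{\partial V_n}{\partial g_k}\Big\|_{L^2(\PP)}\le\frac{C_s\varepsilon}{|n|}\big(\langle n-k\rangle^{-s}+|k|^{-s}\big).
\]
So $\mathbb E(|V|^2+\|DV\|_{HS}^2)\le C_s\varepsilon^2$, and the same holds for $V^N=\pi_NV\pi_N$.

The map $\mathrm{id}+V^N$ is injective on $\cB_1$. Its Jacobian with respect to $\PP$ is
\[
\big|\det(1+DV^N)e^{-\operatorname{tr}DV^N}\big|\exp\big(-\delta V^N-\tfrac12|V^N|^2\big).
\]
The logarithm of the first factor is $O(\|DV^N\|_{HS}^2)$ when that norm is small. By \eqref{gauss} and Chebyshev's inequality, the Jacobian is at least $1/2$ outside a set of probability $C_s\varepsilon^2$. Now let $N\to\infty$ and use \eqref{usc}.
\end{proof}

\section{Vector Field Estimates}\label{s:est}
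\subsection{Scales and Norms}
A \emph{scale} is a number $R\ge R_0=\frac1{30}\log(1/\varepsilon)$. We set
\[
\rho=e^{-R},\qquad h=\rho^{1.7},\qquad r_n=e^{-\min(R,\ 0.8R+0.01d_n,\ 0.99d_n)},\qquad h_n=\min(h,r_n^2/2).
\]
Let $L$ be the number of $n\ge1$ with $d_n\le21R$. A mode is \emph{near} if $|n|\le L$, and \emph{far} otherwise. A near mode is \emph{low} if $d_n\le0.83R$, and \emph{middle} otherwise.

Primes refer to the next scale $R'=1.01R$. Directly from the definitions,
\begin{equation}\label{radii}
\begin{gathered}
\rho^{0.01}\le r_n'/r_n\le1,\qquad r_n'/r_n\le\rho^{0.008}\ \text{ unless $n$ is low},\\
r_n=\rho\ \text{ and }\ r_n'=\rho'\ \text{ if $n$ is far},\qquad h_n\ge\rho^2/2,\qquad h_n'\le h_n/100.
\end{gathered}
\end{equation}
Put $\Lambda=R^4e^{22R/s}$, so that $R^4(L'+1)\le\Lambda$. We write $A\lessapprox B$ if $A\le\Lambda^{C}B$ with an absolute exponent $C$. We take $s_0$ large, and then $\varepsilon$ small, so that all these factors are at most $\rho^{-10^{-5}}$.

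Let $\sigma$ be the power of two in $(h/200,h/100]$. A \emph{cell} is a set
\[
\cC=\{w\text{ real}:\xi_n\le I_n<\xi_n+\sigma\text{ for }n\le L\},\qquad\xi_n\in\sigma\mathbb N_0,
\]
that meets $\cB_1$. Thus $\xi_n\le b_n^2$, and we put $\xi_n=0$ for far $n$. Each cell at scale $R'$ lies in a cell at scale $R$. Writing $\zeta$ for the far part of $w$, we define for $0\le a\le1$
\begin{align*}
\cU_a&=\{I\in\mathbb C^L:|I_n-\xi_n|<e^ah_n\},\\
\cD_a&=\{w:|w_{\pm n}|<e^ar_n\ (n\le L),\ (I_n)_{n\le L}\in\cU_a,\ \|\zeta\|_{\ell^1}<e^a\rho\},\\
\cA&=\Big\{I:(I_n)_{n\le L}\in\cU_0,\ \sum_{n>L}n|I_n|^{1/2}<\rho/10\Big\}.
\end{align*}
On $\cU_a$ we have $|I_n|\le(e^ar_n)^2$. On $\cC\cap\cB_4$ we have $|I_n-\xi_n|\le h_n/10$ for near $n$, and $\sum_{n>L}n|w_n|\le\rho^{10}$. So this set lies in $\cD_0$, and its actions lie in $\cA$.

If $\cC'\subset\cC$, then $\cD_a'\subset\cD_a$ and $\cA'\subset\cA$. Moreover $\cU_a'\times\{0\}$ lies in $\cA$, with room $\Lambda^{-3}\rho^2$ in each of the first $L'$ coordinates.

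We expand functions in terms $c_{\ell,\mathbf n}(I)\,w^\ell\zeta_{n_1}\cdots\zeta_{n_j}$. Here $\ell\in\mathbb Z^L$, $\mathbf n$ is an ordered tuple of far modes, and $c_{\ell,\mathbf n}$ is symmetric in $\mathbf n$ and holomorphic on $\cU_a$. The \emph{size} of such a term is
\[
\sup_{\cU_a}|c_{\ell,\mathbf n}|\ (e^a\rho)^j\prod_{n\le L}(e^ar_n)^{|\ell_n|}.
\]
Sizes are submultiplicative. The \emph{components} of a field $X$ are the functions
\[
X_n/r_n\quad(n\ne0),\qquad X(I_n)/\rho^2\quad(1\le n\le L),\qquad X_0.
\]
The \emph{block} $X_{\ell,q}$ consists of the monomials of $X$ that have $q$ far legs and whose index equals $\ell$ on the near modes.

From now on, near legs are ignored when computing $\nu$, $N_2$ and $W$. In particular, $W=\nu^2$ unless the output is far. Let $|X_{\ell,q}|_a$ be the supremum of size divided by $W$, over all terms of all components of the block. We set
\[
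\|X\|_a=\Big(\sum_{\ell,q}|X_{\ell,q}|_a^{1/3}\Big)^3,
\]
so that $\|\cdot\|_a^{1/3}$ is subadditive. We define $\|X\|_a^*$ in the same way, with $W^*=W/\nu^4$ in place of $W$.

A \emph{generator} is a field whose blocks all have $q\le3$ and $|\ell|\le2R^3$. In a generator, a far output $k$ is either unpaired, in which case $|k|\le\nu$, or paired, in which case any third far leg is at most $\Lambda$. In both cases
\begin{equation}\label{gen}
W^*\le\Lambda/|k|.
\end{equation}

\subsection{The Estimates}
Let $|\ell|_{\rm mid}$ be the sum of $|\ell_n|$ over the middle modes. A block is \emph{negligible} if
\[
q\ge4,\qquad\text{or}\qquad q+|\ell|_{\rm mid}\ge5,\qquad\text{or}\qquad|\ell|>R^3.
\]

\begin{lemma}[Restriction]\label{restr}
Let $\cC'\subset\cC$ and $a_1=\frac12(\frac1R+\frac1{R'})$. Then $\|X\|_{a_1}'\lessapprox\rho^{-0.02}\|X\|_{1/R}$. If all blocks of $X$ are negligible, then $\|X\|'_{a_1}\lessapprox\rho^{0.02}\|X\|_{1/R}$.
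\end{lemma}
\begin{proof}
It suffices to treat one block. We split it according to which far legs become near, and to their values. This gives $\lessapprox(1+2L')^q$ pieces, and so costs a factor $\lessapprox(1+2L')^{3q}$. The weights satisfy $W\le(L'+1)^3W'$. For a mode $n$ that becomes near, the new component $X(I_n)/\rho'^2$ is controlled by $X_{\pm n}/\rho'$.

By \eqref{radii}, the size of each term is multiplied by at most $\rho^{0.01j}$, where
\[
j=\begin{cases}q+0.8|\ell|_{\rm mid}-2&\text{for far outputs, action components and }X_0,\\q+0.8(|\ell|_{\rm mid}-1)_+-1&\text{for near outputs.}\end{cases}
\]
We always have $j\ge q-2$. Since $(1+2L')^3\rho^{0.01}\le1$, this handles $q\ge4$ and gives the first claim. If $q+|\ell|_{\rm mid}\ge5$, then $j\ge2$. If $|\ell|>R^3$, the decrease in $a$ gains a factor $e^{-R^2/300}$.
\end{proof}

In the next two lemmas, $0\le a'<a\le\bar a-10^{-3}/R$ and $\bar a\le1$.

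\begin{lemma}[Commutators]\label{comm}
If $Y$ is a generator, then $\|[X,Y]\|_{a'}\lessapprox(a-a')^{-1}\|X\|_a\|Y\|^*_{\bar a}$.
\end{lemma}
\begin{proof}
By subadditivity we may take one block of each field, with $X=X_{\ell,q}$. For $\varphi\in\{w_n,I_n,y\}$ we have $[X,Y]\varphi=X(Y\varphi)-Y(X\varphi)$. So in each term an inner field differentiates a component of an outer field. It acts on the coefficient $c(I)$, on a near factor, or on a far factor $\zeta_k$. In the last case $k$ is determined by the other legs, so no sum over $k$ occurs.

By Cauchy's estimate and $h_n\ge\rho^2/2$, these derivatives cost $\lessapprox1$ when $Y$ is the outer field. When $X$ is the outer field, they cost $\lessapprox(a-a')^{-1}+|\ell|+q$.

It remains to compare weights. Since indices add, the resulting monomial satisfies $\nu_X\le\max(\nu,\nu_Y)$, and hence $\nu_X^2\nu_Y^{-2}\le\nu^2$. We bound the minimum in the inner weight by $1$.

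For the outer weight, suppose the inner block is $(\ell'',q'')$. A differentiated far input $k$ is at most $L|\ell''|+q''$ times the largest far input of the inner monomial (or times $1$, if there is none). So the outer $N_2$ is at most $1+L|\ell''|+q''$ times the resulting $N_2$. This factor is $\lessapprox1$ if the inner field is $Y$, and $\lessapprox1+|\ell|+q$ if it is $X$.

In each case the factor $|\ell|+q$ occurs only once. Passing from $a$ to $a'$ turns it into $C(a-a')^{-1}$.
\end{proof}

\begin{lemma}[Flows]\label{flow}
Let $Y$ be a real generator with $\mathsf e=\|Y\|^*_{\bar a}\le\rho^{0.24}$, and let $\phi^\tau$ be its flow.
\begin{itemize}
\item[I)] For complex $|\tau|\le\rho^{-1/5}$, $\phi^\tau$ maps $\cD_a$ holomorphically into $\cD_{\bar a}$ and preserves $\ell^1_5$. For $|\tau|\le1$, it moves the near actions by at most $\rho^{2.2}$ and $y$ by at most $\rho^{1/5}$.
\item[II)] If $w\in\cC\cap\cB_3$, then $|\phi^1(w)_n-w_n|\le\rho^{1/5}b_n$ for all $n$.
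\item[III)] Let $E\subset\cC\cap\cB_3$ be compact, with near actions at distance at least $\rho^2/2$ from $\sigma,2\sigma,3\sigma,\dots$. Then $\PP(\phi^1E)\ge\PP(E)-\rho^{0.1}\PP(\cC)$.
\end{itemize}
\end{lemma}
\begin{proof}
Since $W^*\le1$, on $\cD_{\bar a}$ we have $|Y_n|\le C\mathsf er_n$ and $|Y(I_n)|\le C\mathsf e\rho^2$ for near $n$. Also $|Y_0|\le C\mathsf e$, and the far part of $Y$ has $\ell^1$ norm at most $C\mathsf e\rho$. Each output is $\lessapprox$ one plus the largest far input, so $Y$ grows at most linearly in the $\ell^1_5$ norm. This gives I).

On $\cD_{\bar a}\cap\cB_4$, Lemma \ref{prod} gives $|Y_n|\le C\mathsf eb_n$ for all $n$. The fields $Y^N=\pi_NY\pi_N$, $N>\Lambda$, obey the same bounds. So II) holds for their finite-dimensional flows $\phi_N^\tau$. These converge uniformly to $\phi^\tau$ by Gronwall's inequality, which gives II).

For III), note that $\phi_N^\tau E\subset\cC\cap\cB_4$ for $0\le\tau\le1$. The derivative of $\PP(\phi_N^\tau E)$ is the integral over $\phi_N^\tau E$ of
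\[
\mathsf d=\sum_{n\ne0}\partial_nY^N_n-\sum_{n\ge1}\varepsilon_n^{-2}Y^N(I_n).
\]
By \eqref{usc}, it suffices to show that $\int_{\cC\cap\cB_4}|\mathsf d|\,d\PP\lessapprox\rho^{1/5}\PP(\cC)$.

Consider first the modes $|n|\le\Lambda$. Their part of the second sum is $\lessapprox\mathsf e$. The far modes among them contribute $\lessapprox\mathsf e$ to the first sum, by Cauchy's estimate. For the near modes, freeze $\zeta$ and let $J(\tau)$ be the Jacobian of the flow of the near part of $Y^N$. For $|\tau|\le\rho^{-1/5}$ the entries of the differential are at most $\rho^{-3}$, so $\log|J(\tau)|\lessapprox1$. The Borel--Carath\'eodory inequality then bounds the near divergence $(\log J)'(0)$ by $\Lambda^C\rho^{1/5}$.

For $|k|>\Lambda$, write $Y^N_k=y_kw_k+\widetilde Y_k$, where $\widetilde Y_k$ does not contain $w_k$. Its monomials have $\nu\ge|k|$, so $|\widetilde Y_k|\le C\mathsf ek^{-2}b_k$. These terms contribute $C\mathsf e\sum k^{-2}d_k^2\lessapprox\mathsf e$.

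The remaining contribution is
\[
\sum_{\Lambda<k\le N}(y_k+y_{-k})(1-I_k/\varepsilon_k^2).
\]
The $y_k$ depend only on the modes up to $\Lambda$, and $|y_k|\lessapprox\mathsf e/|k|$ by \eqref{gen}. Conditionally on those modes, the summands are independent with mean zero. The conditional $L^2$ norm is therefore $\lessapprox\mathsf e$.
\end{proof}

\begin{lemma}[Frequencies]\label{freq}
On $\cA$, the frequencies of a reversible field $X$ satisfy
\[
|\varpi_n|\lessapprox\|X\|_{1/R},\qquad|\partial_{I_k}\varpi_n|\lessapprox\rho^{-2}\min(1,k/n)\|X\|_{1/R}.
\]
\end{lemma}
\begin{proof}
Here $\nu=1$. If $n$ is far, a term of $\varpi_n$ has $W\le\min(1,k_*/n)$, where $k_*$ is the largest far mode whose action it contains ($k_*=1$ if there is none).

For near $k$, use Cauchy's estimate. For far $k$, differentiate the term, which costs $Cq^3\rho^{-2}$. If $k_*>k$, the extra factor $k_*$ is absorbed by the weight in the definition of $\cA$. The sum over $q$ converges geometrically. If $n$ is near, we use $\min(1,k/n)\ge1/L$.
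\end{proof}

\section{The Iteration}\label{s:it}
\begin{definition}
A reversible field $X=\partial_x^5+Z+F$ is \emph{prepared} on a cell $\cC$ at scale $R$, with constant $\theta$, if the following hold.
\begin{itemize}
\item[a)] $P=F-F_{0,0}-F_{0,2}$ satisfies $\|P\|_{1/R}\le\rho^{1.99}$.
\item[b)] On $\cA$, the frequencies of $F$ satisfy $|\varpi_n|\le\theta$ and $|\partial_{I_k}\varpi_n|\le\theta\min(1,k/n)$.
\end{itemize}
\end{definition}
The blocks $(0,0)$ and $(0,2)$ consist exactly of the index zero monomials with at most three far legs. Throughout, $\theta$ is small in terms of $\alpha,\beta,\gamma$. We put
\[
\omega_n(I)=n^5+\sum_kA_{nk}I_k+\varpi_n(I),\qquad\Omega_\ell=\sum_{n\ge1}\ell_n\omega_n.
\]
On $\cA$ we then have
\begin{equation}\label{om}
|\omega_n-n^5|\le\tfrac18,\qquad|\partial_{I_k}\Omega_\ell|\le C|\ell|k.
\end{equation}
For $w\in\cC\cap\cB_1$, let $\xi'(w)$ be the corner of the cell at scale $R'$ that contains $w$.

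\begin{lemma}[Transversality]\label{trans}
Let $X$ be prepared on $\cC$. Suppose that $|\ell|\le2R^3$ and that $\ell_n\ne0$ for some low $n$. Then, for $D\ge h'$,
\[
\PP\{w\in\cC\cap\cB_1:|\Omega_\ell(\xi'(w))|\le D\}\lessapprox\frac Dh\,\PP(\cC).
\]
\end{lemma}
\begin{proof}
Let $N$ be the largest mode with $d_N\le0.84R$. Since a low mode exists, $N\ge\lfloor e^{R/100s}\rfloor\ge R^{200}$. We first find a vector $z\in\mathbb R^N$ with $|z|\le2$ such that $\partial_z\Omega_\ell\gtrsim1$ at all real points of $\cA$.

\textbf{Case I, $\ell_j\ne0$ for some $j\in[R^7,N]$:} Choose $j'<j$ with $j-j'\le|\ell|$ and $\ell_{j'}=0$. The second term of $A_{nk}$ in \eqref{A} is Lipschitz in $k$, uniformly in $n$. Hence
\[
(\partial_{I_j}-\partial_{I_{j'}})\Omega_\ell=\kappa j\ell_j+O(R^6).
\]
Since $\kappa\ne0$, we may take $z$ to be the difference of the two coordinate vectors, with the appropriate sign.

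\textbf{Case II, otherwise:} Let $\tilde\ell\ne0$ be the part of $\ell$ below $R^7$, and let $V$ be the restriction of $(\kappa+\lambda K)\tilde\ell$ to $k\le R^{30}$. We have $|(K\tilde\ell)_k|\le2R^{10}/k$, so the discarded tail has $\ell^2$ norm $O(R^{-5})$. By Proposition \ref{twist}, $\|V\|_2\ge\frac12c_0\|\tilde\ell\|_2$.

The kernel $1/\max(n,k)$ is bounded on $\ell^2$. So b) and \eqref{A} give
\[
\big\|(k^{-1}\partial_{I_k}\Omega_\ell)_{k\le R^{30}}-V\big\|_2\le C\theta\|\tilde\ell\|_2+R^{-100},
\]
where the last term accounts for the entries of $\ell$ beyond $N$. We take $z_k=V_k/(k\|V\|_2)$.

Now fix the modes beyond $N$. The vector $(I_k)_{k\le N}$ ranges over a cube of side $\sigma$. Its density varies by a bounded factor, since $\sum_{k\le N}\sigma\varepsilon_k^{-2}\le L\rho^{0.02}\le1$. By \eqref{om}, replacing $\xi_k'$ by $I_k$ for $k\le N$ changes $\Omega_\ell$ by $\lessapprox h'$. So the set in question meets each line parallel to $z$ in a set of length $\lessapprox D$. The projection of the cube along $z$ has volume at most $\sqrt N\sigma^{N-1}$, and the lemma follows.
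\end{proof}

\begin{proposition}\label{step}
Let $X$ be prepared on $\cC$ with constant $\theta$. Outside a set of probability $\rho^{0.001}\PP(\cC)$, each $w\in\cC\cap\cB_1$ lies in a cell $\cC'$ that is \emph{good}, in the following sense. There is a real generator $Y$ on $\cC'$ with $\|Y\|^{\prime*}_{a_1}\le\rho^{1/4}$ such that the pullback $(\phi^1)^*X$ is prepared on $\cC'$ with constant $\theta+\rho^{0.1}$. On $\cA'$, the frequencies change by at most $\rho^2$.
\end{proposition}
\begin{proof}
\textbf{Step 1, divisors.} Consider a block $P_{\ell,q}$ that is not negligible. Each of its monomials has a full index $\hat\ell\ne0$ with $|\hat\ell|\le R^3+3$. Let $\hat\nu$ be the largest mode in $\hat\ell$.

Suppose that $\hat\nu>\Lambda^2$. The far legs sum to at most $\Lambda$ in modulus, so there are two or three of them and they contain no pair. The near legs contribute at most $\Lambda^5$ to $\sum k^5\hat\ell_k$. Lemma \ref{phase} II) and \eqref{om} give $|\Omega_{\hat\ell}|\ge\hat\nu^4/4$.

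Only $\lessapprox1$ indices in the block have $\hat\nu\le\Lambda^2$. If such an index vanishes on the low modes, then $|\hat\ell|\le4$, and $|\Omega_{\hat\ell}|\ge1/2$ by \eqref{fact} and \eqref{om}. Call the block \emph{resonant} on $\cC'$ if one of the remaining indices has $|\Omega_{\hat\ell}(\xi')|\le2\Lambda^2h'$. By Lemma \ref{trans}, this happens with probability $\lessapprox\rho^{0.017}\PP(\cC)$.

By \eqref{om}, $\Omega_{\hat\ell}$ varies by at most $\Lambda^2h'$ on $\cU'_{a_1}\times\{0\}$. So in a non-resonant block every index satisfies, on that set,
\begin{equation}\label{div}
|\Omega_{\hat\ell}|\ge\Lambda^{-8}h'\hat\nu^4.
\end{equation}

\textbf{Step 2, Markov's inequality.} Write $P=P^{\rm neg}+P^{\rm res}+P^{\rm nr}$, according to whether the blocks are negligible, resonant or neither. The numbers $|P_{\ell,q}|_{1/R}$ do not depend on $\cC'$. Hence
\[
\int_{\cC\cap\cB_1}\|P^{\rm res}\|_{1/R}^{1/3}\,d\PP\lessapprox\rho^{0.017}\|P\|_{1/R}^{1/3}\,\PP(\cC).
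\]
Outside a set of probability $\rho^{0.001}\PP(\cC)$, we therefore have $\|P^{\rm res}\|_{1/R}\lessapprox\rho^{0.048}\|P\|_{1/R}$. Fix a cell $\cC'$ on which this holds. Lemma \ref{restr} gives
\begin{equation}\label{sizes}
\|P^{\rm neg}+P^{\rm res}\|'_{a_1}\lessapprox\rho^{2.01},\qquad\|P\|'_{a_1},\ \|P^{\rm nr}\|'_{a_1}\lessapprox\rho^{1.97}.
\end{equation}

\textbf{Step 3, the generator.} From now on, blocks and the words near and far refer to scale $R'$. Decompose $P^{\rm nr}=\sum P^{\rm nr}_{\hat\ell}$ by full index, and put
\[
Y=\sum_{\hat\ell}Y_{\hat\ell},\qquad Y_{\hat\ell}=\frac{P^{\rm nr}_{\hat\ell}}{i\,\Omega_{\hat\ell}(I_1,\dots,I_{L'},0,\dots)}.
\]
This is a real generator, and commutation with it preserves reversibility. By \eqref{div} and \eqref{sizes},
\[
\mathsf e=\|Y\|^{\prime*}_{a_1}\lessapprox\rho^{1.97}/h'=\rho^{0.253},
\]
so $\mathsf e\le\rho^{1/4}$.

Let $\cN=\partial_x^5+Z+F_{0,0}+F_{0,2}$, and let $\bar\omega_n$ be its frequencies, with $\bar\omega_{-n}=-\bar\omega_n$ for $n\ge1$. Then $X=\cN+\bar P$, where $\bar P$ is $P$ with these two blocks deleted. We compute
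\[
[\cN,Y]=\sum_{\hat\ell}i(\hat\ell\cdot\bar\omega)Y_{\hat\ell}-\sum_{n\ne0}iY(\bar\omega_n)w_n\partial_n-Y(\bar\omega_0)\partial_0=:P^{\rm nr}+E.
\]
We claim that $\|E\|'_{a_1}\lessapprox\rho'^2\mathsf e$.

In the first sum, the error is $Y_{\hat\ell}$ times $\sum_{k>L'}c_kI_k$. Here $|c_k|\lessapprox\nu$, by \eqref{A} and b). Adding a pair of inputs does not decrease $W$, and $\nu W^*\le W$. So this part obeys the claim.

The other two terms have no action components. We expand $Y(\bar\omega_n)=\sum_k\partial_{I_k}\bar\omega_n\,Y(I_k)$. The coefficient $\partial_{I_k}\bar\omega_n$ has size $\lessapprox k\min(1,k/|n|)$. (If $k$ is near and $n$ is not far, it includes a term linear in the far actions. By b) and Cauchy's estimate, that term has size $\lessapprox\rho'^2/\rho^2$.)

For near $k$, the coefficient is $\lessapprox\min(1,1/|n|)$, and $Y(I_k)/\rho'^2$ is a component of $Y$. For far $k$, we write $Y(I_k)=w_{-k}Y_k+w_kY_{-k}$ and use \eqref{gen} to cancel the factor $k$. The resulting monomial has inputs $n$ and $\mp k$, so its weight is at least $\min(1,k/|n|)$. This proves the claim.

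\textbf{Step 4, the new field.} Let $\operatorname{ad}=[Y,\cdot\,]$, so that $\operatorname{ad}\cN=-P^{\rm nr}-E$. The Lie series gives
\[
(\phi^1)^*X=\cN+(\bar P-P^{\rm nr})+\mathcal R,\qquad\mathcal R=-E+\sum_{j\ge1}\operatorname{ad}^j\Big(\frac{\bar P}{j!}-\frac{P^{\rm nr}+E}{(j+1)!}\Big).
\]
This is an identity of holomorphic maps from $\cD'_{1/R'}\cap\ell^1_5$ to $\ell^1\times\mathbb C$. Indeed, by Lemma \ref{flow}, $(\phi^\tau)^*X$ is holomorphic in $\tau$, and the Lie series is its Taylor series.

We have $a_1-1/R'=0.005/R'$. Applying Lemma \ref{comm} $j$ times, with equal decrements in $a$, shows that $\operatorname{ad}^j$ costs at most $j!\,(\Lambda^C\mathsf e)^j$. Hence
\[
\|\mathcal R\|'_{1/R'}\lessapprox(\rho^{1.97}+\rho'^2)\,\mathsf e,\qquad\text{so}\qquad\|\mathcal R\|'_{1/R'}\le\rho^{2.2}.
\]
The new $P$ is $P^{\rm neg}+P^{\rm res}+\mathcal R$ with two blocks deleted. Its norm is $\lessapprox\rho^{2.01}$, and therefore at most $\rho^{2.0099}=\rho'^{1.99}$. This gives a).

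The index zero part of $F$ changes only by that of $\mathcal R$. Lemma \ref{freq} then gives b) and the last assertion.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:pf}
\subsection{The Good Set}
Let $R_k=1.01^kR_0$. In this section, a subscript $k$ on $\rho$, $\sigma$ or $L$ refers to this scale. At scale $R_0$ all modes are far, and there is only one cell. Lemma \ref{reduce} gives $\|F\|_{1/R_0}\le C\rho_0^3$. By Lemma \ref{freq}, $X^{(0)}$ is prepared with constant $\rho_0^{1/2}$.

We iterate Proposition \ref{step}. The constants $\theta$ stay below $C\rho_0^{0.1}$. Each chain of good cells $\cC_1\supset\dots\supset\cC_k$ yields time one maps $\phi_1,\dots,\phi_k$ and a prepared field $X^{(k)}=\Xi_k^*X^{(0)}$, where
\[
\Xi_k=\phi_1\circ\dots\circ\phi_k,\qquad\Xi_k(w,y)=(\Psi_k(w),\,y+\psi_k(w)).
\]
The maps $\Psi_k$ and $\psi_k$ are holomorphic and bounded by $1$ on the domain $\cD_{1/R_k}$ of $\cC_k$.

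Let $\cG$ be the set of $w\in\cB_1$ with the following properties:
\begin{itemize}
\item for every $k\ge1$, $w$ lies in a good cell $\cC_k$;
\item for every $k\ge1$ and $n\le L_k$, $I_n$ is at distance at least $\rho_k^2$ from $\sigma_k,2\sigma_k,\dots$;
\item $I_n\ge\varepsilon n^{-2}\varepsilon_n^2$ for all $n$.
\end{itemize}
Each $I_n$ is exponentially distributed. So the second condition fails at scale $R_k$ with probability at most $4L_k\rho_k^2/\sigma_k$, and the third fails with probability $O(\varepsilon)$. Hence $\PP(\cG)\ge1-C\rho_0^{0.001}$. The set $\cG$ is compact, and it is a union of tori $\{I=\text{const}\}$, each homeomorphic to $\mathbb T^{\mathbb N}$.

Let $w\in\cG$ and $j\le k$. By Lemma \ref{flow}, the point $\phi_{j+1}\circ\dots\circ\phi_k(w)$ lies in $\cC_j\cap\cB_2$ and keeps at least half of the margin $\rho_j^2$. Moreover,
\begin{equation}\label{close}
|\Psi_k(w)_n-w_n|\le C\rho_0^{1/5}b_n.
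\end{equation}
Apply Cauchy's estimate to $\tau\mapsto\Xi_k\circ\phi_{k+1}^\tau$ on the disc of Lemma \ref{flow} I). This shows that $\Xi_{k+1}-\Xi_k=O(\rho_k^{1/5})$ on $\cG$. So $\Psi_k$ and $\psi_k$ converge uniformly on $\cG$ to continuous maps $\Psi$ and $\psi$. The map $\Psi$ commutes with translations, and $\psi$ is translation invariant.

On each torus, $\Psi=\Psi_j\circ\Psi^{(j)}$, where $\Psi_j$ is injective and the tail $\Psi^{(j)}$ tends to the identity. So $\Psi$ is injective on each torus.

\subsection{The Solutions}
Fix $w\in\cG$, and let $\omega_n^k$, $n\ge0$, be the frequencies of $X^{(k)}$ at $\pi_{L_k}w$. By Proposition \ref{step} and the bounds on $\partial_{I_k}\omega_n$, they converge to limits $\omega_n^\infty$. Let $w^k(t)$ be the rotation of $\pi_{L_k}w$ with frequencies $\omega^k_n$. The curve $(w^k(t),\omega_0^kt)$ is an orbit of $X^{(k)}-P^{(k)}$.

On this curve $\zeta=0$, so $P^{(k)}$ agrees with the sum $P^\flat$ of its monomials that have no far inputs. These have $W\le(1+L_k|\ell|)^2$. Hence $P^\flat$ obeys the pointwise bounds in the proof of Lemma \ref{flow} I) on $\cD_{1/2R_k}$, with $\mathsf e\lessapprox\rho_k^{1.99}$. Its flow from $w^k(t)$ therefore exists for complex times up to $\rho_k^{-1}$. Cauchy's estimate gives $D\Xi_k\,P^{(k)}=O(\rho_k)$ along the curve.

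Thus the image of the curve under $\Xi_k$ is an orbit of $X^{(0)}$, up to an error $O(\rho_k)$ in the equation. It stays in $\cB_2$, where $X^{(0)}$ is continuous. Passing to the limit in the integral equation gives an exact orbit.

We now undo $\cT$ and \eqref{gauge}. Put
\[
\mathsf U(w)(x)=\big(\cT^{-1}\Psi(w)\big)(x+\psi(w)),\qquad\omega_n=\omega_n^\infty+n\omega_0^\infty.
\]
Then $\mathsf U(e^{i\omega t}w)$ solves \eqref{eq} for all $t$. By \cite{KT}, it is the only solution in $C_tH^1$ with its datum.

Translation by $\psi(w)$ is a homeomorphism of each torus. So on each torus $\mathsf U$ is continuous and injective, and has the same image as $\cT^{-1}\Psi$. This proves I) for all data in $\cT^{-1}\Psi(\cG)$. Assertion III) follows from \eqref{close} and the bound on $\cT$ before Lemma \ref{ramer}.

For II), fix $\ell\ne0$ with $\sum n\ell_n=0$, so that $\ell\cdot\omega=\ell\cdot\omega^\infty$. At all large scales, $\ell$ satisfies the hypotheses of Lemma \ref{trans}, and $|\ell\cdot\omega-\Omega_\ell(\xi')|\lessapprox h'$. Hence the set where $\ell\cdot\omega=0$ has probability $\lessapprox h'/h$ at every large scale, and is null. By inner regularity in the actions, we may shrink $\cG$ to a compact union of tori on which II) holds, losing probability at most $\varepsilon$.

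\subsection{The Measure of the Data}
We apply $\phi_k,\phi_{k-1},\dots,\phi_1$ to $\cG$ in turn. At level $j$, the part of the current set that lies in a cell $\cC_j$ stays in that cell. By Lemma \ref{flow} III), it loses probability at most $\rho_j^{0.1}\PP(\cC_j)$. The cells at one level are disjoint, so
\[
\PP(\Psi_k\cG)\ge\PP(\cG)-\sum_j\rho_j^{0.1}.
\]
By \eqref{usc}, the same bound holds for $\Psi(\cG)$. Finally, Lemma \ref{ramer}, applied to the compact subsets of $\cB_1\setminus\cT^{-1}\Psi(\cG)$, gives
\[
\PP\big(\cT^{-1}\Psi(\cG)\big)\ge1-C\rho_0^{0.001}.
\]
Since $\rho_0=\varepsilon^{1/30}$, this completes the proof. \qed

\section{Appendix: Non-degeneracy of the Twist Matrix}\label{s:app}
We prove Proposition \ref{twist}. Norms and inner products are those of real $\ell^2$, and $x$ is finitely supported unless stated otherwise.

\textbf{Positivity:} The kernel of $K$ is $H(\log(k/n))$, where $H(y)=e^y/(1+2\cosh2y)$. For $-3<\Re z<1$,
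\[
\widehat H(z)=\int H(y)e^{zy}\,dy=\frac{\pi/\sqrt3}{1+2\cos(\pi(1+z)/3)}.
\]
Thus $\widehat H(i\xi)$ is a positive multiple of $1+i\sqrt3\tanh(\pi\xi/6)$, and
\begin{equation}\label{pos}
\langle Kx,x\rangle=\frac1{2\pi}\int\Re\widehat H(i\xi)\,\Big|\sum x_nn^{i\xi}\Big|^2d\xi\ge0.
\end{equation}
This settles the case $\kappa>0$, and the case $\lambda=0$ is trivial. It remains to bound $K-\mu$ from below for $\mu=-\kappa/\lambda>0$.

\textbf{A virial estimate:} For $0<\eta\le\pi/12$, define a real function $H_\eta$ by
\[
\widehat H_\eta(z)=\eta^{-1}\tan\big(\eta(\tfrac12-z)\big)\widehat H(z),
\]
and let $K_\eta$ have kernel $H_\eta(\log(k/n))$. We have
\[
\frac{\Re\widehat H_\eta(i\xi)}{\Re\widehat H(i\xi)}=\frac{\sin\eta+\sqrt3\tanh(\pi\xi/6)\sinh2\eta\xi}{\eta(\cos\eta+\cosh2\eta\xi)}\ge\frac{\tan(\eta/2)}\eta\ge\frac12.
\]
As in \eqref{pos}, it follows that $\langle K_\eta x,x\rangle\ge\frac12\langle Kx,x\rangle$.

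Extend $Kx$ and $K_\eta x$ to functions $f$ and $f_\eta$ of real $k>0$. On $\Re z=1/2$, the tangent is imaginary and has modulus at most $1$. Plancherel's theorem gives
\[
\int_0^\infty ff_\eta\,dk=0,\qquad\int_0^\infty f_\eta^2\,dk\le\eta^{-2}\int_0^\infty f^2\,dk.
\]
By shifting contours, $H$, $H_\eta$ and their derivatives are $O(\min(e^{2.9y},e^{-0.9y}))$, uniformly in $\eta$. Let $\varphi(k)$ be a product of two such kernels, at $\log(k/n)$ and $\log(k/m)$. The Euler--Maclaurin formula gives
\[
\Big|\sum_{k\ge1}\varphi(k)-\int_0^\infty\varphi\Big|\le C\int_0^\infty|\varphi^{(4)}|\le C(nm)^{-3/2}.
\]
Put $[x]=\sum n^{-3/2}|x_n|$. It follows that $\|K_\eta x\|\le C_\eta(\|Kx\|+[x])$. It also follows that the form $\mathcal P_\eta(x)=\langle Kx,K_\eta x\rangle$ has entries $O((nm)^{-3/2})$, uniformly in $\eta$. With $r=(K-\mu)x$,
\begin{equation}\label{vir}
\frac\mu2\big(\mu\|x\|^2+\langle r,x\rangle\big)\le\mu\langle K_\eta x,x\rangle=\mathcal P_\eta(x)-\langle r,K_\eta x\rangle.
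\end{equation}
Taking $\eta=\pi/12$ and using $\|Kx\|\le\mu\|x\|+\|r\|$, we obtain
\begin{equation}\label{fred}
\|x\|\le C_\mu\big(\|(K-\mu)x\|+[x]\big).
\end{equation}

\textbf{The set $\Sigma$:} Let $\Sigma$ be the set of $\mu>0$ for which there are finitely supported unit vectors $x^j$ with $(K-\mu)x^j\to0$. The proposition holds for $\mu\notin\Sigma$ by definition.

Let $\mu\in\Sigma$. The seminorm $[\,\cdot\,]$ is compact on $\ell^2$. So \eqref{fred}, applied to differences, shows that a subsequence of $x^j$ converges to a unit vector $x$, with $Kx^j\to\mu x$. The operator $K$ is symmetric for the inner product $\sum k^{-2}x_kx_k'$. Limits that belong to different $\mu$ are therefore orthogonal for this inner product, and $\Sigma$ is countable.

\textbf{The location of $\Sigma$:} In \eqref{vir}, let $j\to\infty$ and then $\eta\to0$. Since $H_\eta\to H'+H/2$, we get
\begin{equation}\label{contra}
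\mu^2/2\le\mathcal P(x),
\end{equation}
where $\mathcal P$ is the bounded form that equals $\frac14\sum_{k\in\mathbb Z}(zf^2)'(k)$ on finitely supported vectors.

Here $f=\sum x_nf_n$ with $f_n(z)=nz^3/(n^4+n^2z^2+z^4)$. Its poles are $\pm z_n$ and $\pm\overline{z_n}$, where $z_n=ne^{i\pi/3}$. The residue theorem gives
\[
\mathcal P=-\Re\sum_n\operatorname*{Res}_{z=z_n}\frac{\pi^2zf(z)^2}{\sin^2\pi z}.
\]
To evaluate the residues we use, for $m\ne n$,
\[
f_n(z)=\frac{in^2}{2\sqrt3\,z_n}\Big(\frac1{z-z_n}+\frac{3/2-i/\sqrt3}{z_n}+O(z-z_n)\Big),\qquad\Im f_m(z_n)=\frac{\sqrt3\,mn^5}{2(m^6-n^6)}.
\]
The numbers $e_n=\pi^2/\sin^2\pi z_n$ and $\tau_n=i\cot\pi z_n$ are real, and the result is
\[
\mathcal P(x)=\sum_n\frac{n^2e_n}{12}\big(\sqrt3\pi n\tau_n-3\big)x_n^2+\sum_n\sum_{m\ne n}\frac{e_nmn^7}{2(m^6-n^6)}\,x_nx_m.
\]

We have $e_1=0.1696\ldots$, $\tau_1=0.9913\ldots$, $e_2=-0.000741\ldots$, and $|e_n|\le40e^{-\sqrt3\pi n}$. The coefficient of $x_1^2$ is below $0.034$, and that of $x_2^2$ is negative. By Cauchy--Schwarz, the inner sums for $n=1$ and $n=2$ are at most $0.0014$ and $0.0004$ on the unit sphere. All terms with $n\ge3$ together are at most $0.0001$. Hence
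\[
\mathcal P(x)\le0.034\,x_1^2+0.002.
\]
For $\mu\ge3/10$ this contradicts \eqref{contra}.

For $\mu=1/6$, the first row of $Kx=\mu x$ reads
\[
-\frac{x_1}6=\sum_{n\ge2}\frac{nx_n}{n^4+n^2+1}.
\]
The coefficients on the right have $\ell^2$ norm below $0.103$. So $x_1^2\le0.382(1-x_1^2)$, which gives $x_1^2\le0.28$. Then $\mathcal P(x)\le0.012<1/72$, again contradicting \eqref{contra}. Thus $\Sigma\subset(0,\frac3{10})\setminus\{\frac16\}$. \qed

\end{document}
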